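\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb,enumerate}
\usepackage[numbers]{natbib}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\newtheorem{procedure}{Procedure}
\newtheorem{fact}{Fact}
\newtheorem{remark}{Remark}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\R}{\mathrm{R}}
\newcommand{\Q}{\mathrm{Q}}
\newcommand{\List}{\mathrm{List}}
\newcommand{\Search}{\mathrm{Search}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cc}[1]{\mathsf{#1}^{\mathrm{cc}}}

\title{Exponential Quantum Communication Advantage for\\ Total Functions with Short Certificates}
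\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Quantum communication can be exponentially cheaper than randomized communication. This is known for total search problems whose solutions can be verified, and since 2026 also for total Boolean functions. In this paper, we settle whether it can happen for a total Boolean function with short nondeterministic certificates. We construct total functions on $L$-bit inputs whose nondeterministic and quantum complexities are both $O(\log L)$ and whose randomized complexity is $L^{\Omega(1)}$. Thus $\cc{NP}\cap\cc{BQP}\not\subseteq\cc{BPP}$ without any promise on the inputs, and the gap is optimal up to the constant in the exponent. The main tool is a reduction from search to decision: every verifiable total search problem has, up to polylogarithmic factors, the same randomized complexity as some total function with short certificates. The reduction also gives a separation in which the quantum protocol has one-sided error and finds the certificate.
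\end{abstract}

\section{Introduction}

Many communication problems ask whether a short witness exists. Two people comparing calendars, for example, want to know if they have a free slot in common. Such a slot may be hard to locate, but once it is named, each person can confirm it alone. Total problems of this kind form the class $\cc{NP}$. Each of them asks whether two sets intersect, where Alice's set comes from one fixed family, Bob's set comes from another, and every pair is a legal input.

How much can quantum messages help on these problems? When the two families contain all sets, the saving is only quadratic \citep{bcw,razborov03}. Special families might allow more, but short witnesses are a strong restriction. If both answers have short witnesses, there is an efficient deterministic protocol \citep{auy}. If one answer has short witnesses, the deterministic complexity is polynomial in the witness length and the logarithm of the rank \citep{ls}. It is therefore polynomial in the witness length and the \emph{exact} quantum complexity \citep{bdw}. The remaining case is bounded error. Writing $\N$, $\Q$ and $\R$ for nondeterministic, quantum and randomized communication complexity, the question is whether
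\begin{equation}\label{eq:question}
\R(F)\le \mathrm{poly}\big(\N(F),\Q(F)\big)\quad\text{for every total Boolean function }F.
\end{equation}

In this paper, we show that \eqref{eq:question} fails exponentially. Theorem~\ref{thm:main} gives total functions on $L$-bit inputs with
\[
\N(F)=O(\log L),\qquad \Q(F)=O(\log L),\qquad \R(F)=L^{\Omega(1)}.
\]
The value of $F$ is determined by one cell of a table that is secret-shared between the players. The address of this cell is stored, also in shared form, at \emph{every} solution of a total search problem. Since a solution always exists, a nondeterministic protocol can guess one and inspect a single cell. A quantum protocol can compute the address. We prove that a randomized protocol cannot tell this arrangement from independent random tables unless it can solve the search problem.

Sections~\ref{sec:setup} and~\ref{sec:lower} give the upper and lower bounds for a general construction. Section~\ref{sec:search} derives the reduction from search to decision, and Section~\ref{sec:log} obtains the separation displayed above.

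\subsection{Related Work}

Exponential quantum advantage for partial functions goes back to Raz \citep{raz}. G\"o\"os, Gur, Jain and Li \citep{ggjl} obtained it for a total search problem with verifiable solutions, building on \citep{yz}; see \citep{adgg} for later separations for search problems. Table~1 of \citep{ggjl} compares separations by whether the problem is a function, whether it is total, and whether it is in $\mathsf{NP}$. None of its entries has all three properties.

Gavinsky \citep{gav1} gave the first exponential separation for a total Boolean function. He combined cheat sheets \citep{abk,anshu} with the fully linear proofs of Boneh et al.\ \citep{boneh}. Le Gall \citep{legall} improved the separation through a general conversion from partial to total functions, and Wang and Wu \citep{ww} used the same ingredients to construct easy functions without large monochromatic rectangles. These results do not supply short nondeterministic certificates. In fact, Gavinsky \citep{gav2} used his function to show that $\cc{BQP}\not\subseteq\cc{MA}$. On the other side, quantum and classical complexity are polynomially related for total AND-functions \citep{and}.

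To our knowledge, the functions constructed here are the first to combine an exponential advantage with all three properties. Our quantum protocols are interactive, whereas the protocol of \citep{ggjl} uses simultaneous messages.

\section{Setup and Main Method}\label{sec:setup}

Alice holds $x\in\cX$ and Bob holds $y\in\cY$, where both sets are finite. A \emph{rectangle} is a product of a subset of $\cX$ and a subset of $\cY$. For a total Boolean function $F$, we let $\N(F)$ be the base-two logarithm of the least number of rectangles whose union is $F^{-1}(1)$. We write $\R$ for public-coin randomized complexity, and $\Q$ for quantum complexity without shared entanglement or randomness. Both allow error $1/3$ on every input. The output of a classical protocol is part of its transcript. Duplicating rows or columns changes none of these measures, so a function on $\cX\times\cY$ can be regarded as a total function on bit strings of length $\lceil\log\max(|\cX|,|\cY|)\rceil$.

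Our construction starts from an \emph{address function}
\[
A:\cX\times\cY\to\cA\cup\{\bot\},
\]
where $\cA$ is a finite set and $\bot$ means that the input has no address. We need two properties.

\begin{assumption}\label{asmp}
For some integer $s\ge\max(2,|\cA|)$, the following hold.
\begin{enumerate}
\item There are at most $s$ rectangles, each labeled by an element of $\cA$, whose union is all of $\cX\times\cY$. If $A(x,y)=a\ne\bot$, every one of these rectangles that contains $(x,y)$ has label $a$.
\item There are maps $x\mapsto\bar x$ and $y\mapsto\bar y$ into bit strings such that, for each $a\in\cA$, the predicate $A(x,y)=a$ is computed from $(\bar x,\bar y)$ by a circuit with constants, XOR gates and at most $s$ binary AND gates.
\end{enumerate}
\end{assumption}

Condition~1 is the source of the short certificates. The rectangles must also cover the inputs that have no address, although their labels may disagree there. Condition~2 allows the players to check a claimed address when a proof is shared between them. This is the content of the next lemma, which is the fully linear proof system of \citep{boneh}. We reprove it in Appendix~\ref{app:pcp}.

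\begin{lemma}\label{lem:pcp}
Suppose that Condition~2 holds. There are a field $\F$ with $20s\le|\F|<40s$, a vector space $\cP$ of dimension $2s-1$ over $\F$, and for each $(a,x,y)$ a family of tests on $\cP$ indexed by $r\in\F$, with the following properties. Call $p\in\cP$ a \emph{proof for} $(a,x,y)$ if it passes all these tests.
\begin{enumerate}[(i)]
\item There is exactly one proof if $A(x,y)=a$, and there is none otherwise.
\item An element that is not a proof passes fewer than $|\F|/10$ tests.
\item Suppose that Alice holds $(x,p)$, Bob holds $(y,p')$, and both know $(a,r)$. Then Bob can determine whether $p+p'$ passes test $r$ from a deterministic message of Alice consisting of four field elements.
\end{enumerate}
\end{lemma}

We now give Alice a table $P\in\cP^{\cA}$ and Bob a table $P'\in\cP^{\cA}$, and define the total function
\begin{equation}\label{eq:F}
F_A\big((x,P),(y,P')\big)=
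\begin{cases}
0&\text{if $P_a+P'_a$ is a proof for $(a,x,y)$ for some $a\in\cA$},\\
1&\text{otherwise}.
\end{cases}
\end{equation}
The tables add $O(s^2\log s)$ bits to each input.

\subsection{Predicting and Checking an Address}

Let $\Gamma$ be any protocol, classical or quantum, that outputs an address.

\begin{procedure}[Predict and check]\label{proc}
\leavevmode
\begin{enumerate}
\item Run $\Gamma$ on $(x,y)$ and make its output $\hat a$ known to both players.
\item Alice draws $r\in\F$ uniformly and sends it to Bob.
\item Apply test $r$ for $(\hat a,x,y)$ to $P_{\hat a}+P'_{\hat a}$, and report whether it passes.
\end{enumerate}
\end{procedure}

Apart from $\Gamma$, the procedure uses $O(\log s)$ bits. It rarely passes on a $1$-input, however poor the predictor is.

\begin{theorem}\label{thm:upper}
Suppose that Assumption~\ref{asmp} holds.
\begin{enumerate}[(a)]
\item $\N(F_A)\le 6\log s+27$.
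\item Suppose that $\Gamma$ has cost $q$ and outputs $A(x,y)$ with probability at least $1/4$ whenever $A(x,y)\ne\bot$. Then $F_A$ has a bounded-error protocol of cost $O(q+\log s)$ in the same model.
\item Suppose that $\Gamma$ has cost $q$ and, on every input, finds a rectangle of Condition~1 containing that input with probability at least $2/3$. Then $F_A$ has a bounded-error protocol of cost $O(q+\log s)$ in the same model that outputs $1$ only together with a valid certificate from (a). In particular, it never errs on a $0$-input.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) A certificate consists of a rectangle from Condition~1, with label $a$, together with an element $r\in\F$ and a message in $\F^4$. Alice checks that $x$ is a row of the rectangle and that the message is the one she would send for $(a,r)$ and $P_a$. Bob checks that $y$ is a column of the rectangle and that, given this message and $P'_a$, the test fails. Each certificate is accepted on a rectangle, and there are at most $s(40s)^5$ certificates.

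If $F_A=1$, take any rectangle of Condition~1 containing $(x,y)$. The cell named by its label does not hold a proof, so some test fails and some certificate is accepted. If $F_A=0$, some cell $a$ holds a proof, and $A(x,y)=a$ by Lemma~\ref{lem:pcp}(i). Every rectangle containing $(x,y)$ then has label $a$, so no certificate is accepted.

(b) If $F_A=1$, no cell holds a proof, and Procedure~\ref{proc} passes with probability below $1/10$. If $F_A=0$, it passes whenever $\hat a=A(x,y)$, which has probability at least $1/4$. A constant number of repetitions distinguishes these cases.

(c) Use two bits to check that the rectangle found contains $(x,y)$. If it does, run Steps~2 and~3 with its label, and output $1$ if the test fails. A failed test yields an accepted certificate. On a $1$-input this happens with probability at least $(2/3)(9/10)=0.6$, so two attempts suffice.
\end{proof}

\begin{remark}
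The shared table of proofs in \eqref{eq:F} follows \citep{gav1,legall}. In such a construction, the direct way to certify $F_A=1$ is to refute every cell, since the input may have no address. Condition~1 reduces this to refuting one cell. Our task in Sections~\ref{sec:search} and~\ref{sec:log} is to meet Condition~1 while keeping the address hard to find classically.
\end{remark}

\section{Classical Lower Bound}\label{sec:lower}

In this section, we show that every randomized protocol for $F_A$ can be turned into a predictor of the address. Define $\List(A)$ as the least integer $k\ge1$ for which some public-coin protocol of cost at most $k\log s$ outputs a list of at most $k$ addresses, and this list contains $A(x,y)$ with probability at least $2/3$ whenever $A(x,y)\ne\bot$. See Appendix~\ref{app:lower} for the proofs of the two results below.

\begin{theorem}\label{thm:lower}
Under Assumption~\ref{asmp}, $\R(F_A)=\Omega(\List(A))$, with an absolute implied constant.
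\end{theorem}

The proof compares tables in which some cells have been planted with tables that have been drawn afresh. Let $I$ be a finite set and $G$ a finite abelian group. Let $\Pi$ be a public-coin protocol in which Alice holds $(x,U)$ and Bob holds $(y,V)$, with $U,V\in G^I$. Fix $(x,y)$, a set $S\subseteq I$, and a vector $d\in G^S$ that may depend on the public coins. Consider two experiments:
\begin{align*}
\text{null:}&\quad U\text{ and }V\text{ are independent and uniform};\\
\text{planted:}&\quad (U,V)\text{ is uniform subject to }U_S+V_S=d.
\end{align*}
Let $\Delta(x,y,S,d)$ be the total variation distance between the two laws of the pair (public coins, transcript).

\begin{lemma}[Detection implies prediction]\label{lem:plant}
Let $\Pi$ have cost $c\ge1$, and let $0<\eta<1$. There is a public-coin protocol on inputs $(x,y)$, of cost $O((c/\eta)\log(2|I|))$, that outputs a set $\Lambda\subseteq I$ of size at most $2c/\eta$ such that, for all $x,y,S,d$,
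\[
\P(\Lambda\cap S\ne\emptyset)\ \ge\ \tfrac12\Delta(x,y,S,d)^2-\eta .
\]
\end{lemma}

\begin{remark}
For a single planted cell, Lemma~\ref{lem:plant} is close in spirit to the lower bound for lookup functions in \citep{anshu}. We will also apply it when $S$ is the set of all solutions of a search problem. There it matters that the bound has no dependence on $|S|$, which may be exponentially larger than $c$.
\end{remark}

\section{From Search to Decision}\label{sec:search}

Let $B_1,\dots,B_M$, with $M\ge2$, be rectangles whose union is $\cX\times\cY$. The associated problem $\Search$ is to output an element of the nonempty set
\[
S(x,y)=\{w\in[M]:(x,y)\in B_w\}.
\]
This is the standard form of a verifiable total search problem: each rectangle corresponds to a solution together with an accepting transcript of the verifier.

We attach a shared label to every possible solution. Let $G=\{0,1\}^m$ under bitwise addition, give Alice $U\in G^M$ and Bob $V\in G^M$, and set
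\begin{equation}\label{eq:label}
A\big((x,U),(y,V)\big)=a\quad\Longleftrightarrow\quad U_w+V_w=a\ \text{ for all }w\in S(x,y).
\end{equation}
At most one $a$ qualifies because $S(x,y)\ne\emptyset$. The value is $\bot$ if none does.

This address function satisfies Assumption~\ref{asmp}. For Condition~1, take the $M|G|^2$ rectangles
\begin{equation}\label{eq:cover}
\{(x,y)\in B_w,\ U_w=u,\ V_w=v\},\qquad\text{with label }u+v.
\end{equation}
For Condition~2, let $\bar x$ consist of $U$ and the $M$ bits recording whether $x$ is a row of $B_w$, and define $\bar y$ in the same way. Then \eqref{eq:label} is computed with $O(Mm)$ AND gates.

\begin{theorem}\label{thm:search}
Choose $m$ so that $4M\le|G|<8M$, and let $F=F_A$ for the address function \eqref{eq:label}. Then $\N(F)=O(\log M)$, and
\[
\Omega\Big(\frac{\R(\Search)}{\log^2M}\Big)\le \R(F)\le O\big(\R(\Search)+\log M\big),
\qquad
\Q(F)=O\big(\Q(\Search)+\log M\big).
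\]
The protocols in both upper bounds never err on $0$-inputs, and they exhibit a certificate whenever they output $1$.
\end{theorem}

See Appendix~\ref{app:search} for the proof. We apply the theorem to the following result.

\begin{fact}[{\citep[Theorem~1]{ggjl}}]\label{fact:ggjl}
There is a total two-party relation on inputs of $2^{\Theta(n)}$ bits, whose solutions have $\mathrm{poly}(n)$ bits and can be verified deterministically with $\mathrm{poly}(n)$ bits of communication, such that the following hold. It has a quantum simultaneous-message protocol of cost $\mathrm{poly}(n)$ without shared entanglement or randomness, and its two-way randomized complexity is $2^{n^{\Omega(1)}}$.
\end{fact}

\begin{corollary}\label{cor:onesided}
For infinitely many $L$, there is a total function $F$ on $L$-bit inputs with $\N(F)=\mathrm{polylog}(L)$ and $\R(F)\ge2^{(\log L)^{\Omega(1)}}$, such that a quantum protocol of cost $\mathrm{polylog}(L)$ finds a certificate with probability at least $2/3$ on every $1$-input.
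\end{corollary}

\begin{proof}
The solutions and accepting transcripts in Fact~\ref{fact:ggjl} define $M=2^{\mathrm{poly}(n)}$ rectangles. Finding a rectangle yields a solution, so $\R(\Search)\ge2^{n^{\Omega(1)}}$. With Bob acting as the referee, the quantum protocol followed by the verifier gives $\Q(\Search)=\mathrm{poly}(n)$. Apply Theorem~\ref{thm:search}. The resulting input length satisfies $2^{\Omega(n)}\le L\le2^{\mathrm{poly}(n)}$.
\end{proof}

\begin{remark}
In query complexity, Ben-David and Kundu \citep{bk} use pointers to pass from verifiable relations to \emph{partial} functions, and \eqref{eq:label} plays a similar role. A conversion to total functions that preserves quantum advantage is impossible in that model. Verifiable search problems admit exponential query speedups \citep{yz}, while total functions do not \citep{beals}.
\end{remark}

\section{Logarithmic versus Polynomial Cost}\label{sec:log}

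Next, we reduce both upper bounds to $O(\log L)$ and raise the lower bound to $L^{\Omega(1)}$. The quantum protocol will no longer solve the search problem. It will read the address from a separate hint, which is useless to a classical protocol. Let $n=2^m$ and $G=\{0,1\}^m$.

\paragraph{The search problem.}
We use the matching game of Raz and Wigderson \citep{rw}. On a set of $3n$ vertices, Alice holds a set $x$ of $n$ disjoint edges and Bob holds a set $y$ of $n-1$ vertices. They must find an edge of $x$ that avoids $y$. Such an edge always exists. The rectangles are $B_w=\{x:w\in x\}\times\{y:w\cap y=\emptyset\}$, one for each of the $M=\binom{3n}{2}$ pairs $w$ of vertices.

\paragraph{The hint.}
For $\varphi,\psi:G\to\{\pm1\}$ and $a\in G$, define
\[
\Phi_a(\varphi,\psi)=n^{-3/2}\sum_{u,v\in G}\varphi(u)(-1)^{u\cdot v}\psi(v)(-1)^{a\cdot v}.
\]
This is Aaronson's forrelation \citep{aaronson} with a hidden shift, as in R\"otteler's algorithm for bent functions \citep{roetteler}. We split the $2n$ signs of $(\varphi,\psi)$ between the players by the index gadget. With $K=(2n)^{256}$, Alice holds $\xi\in[K]^{2n}$, Bob holds $\zeta\in(\{\pm1\}^K)^{2n}$, and the $j$th sign is $\zeta_j(\xi_j)$.

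\paragraph{The address.}
For $U,V\in G^M$, we set
\begin{equation}\label{eq:hint}
A\big((x,U,\xi),(y,V,\zeta)\big)=a\quad\Longleftrightarrow\quad
\begin{cases}
U_w+V_w=a\text{ for all }w\in S(x,y),\text{ and}\\
\Phi_a(\varphi,\psi)\ge1/2,
\end{cases}
\end{equation}
and $A=\bot$ if no $a$ qualifies. The first requirement serves the nondeterministic protocol, and the second serves the quantum protocol. See Appendix~\ref{app:main} for the proof of the following theorem.

\begin{theorem}\label{thm:main}
Let $F=F_A$ for the address function \eqref{eq:hint}. Then $F$ is a total Boolean function on inputs of $L=n^{\Theta(1)}$ bits, and
\[
\N(F)=O(\log n),\qquad \Q(F)=O(\log n),\qquad \R(F)=\Omega(n^{1/4}).
\]
In particular, $\cc{NP}\cap\cc{BQP}\not\subseteq\cc{BPP}$ for total functions.
\end{theorem}

The theorem is tight in two respects. First, $\R(F)\le2^{\N(F)}+1$ for every $F$, because Alice can announce which rectangles of a cover have her input as a row. Hence $\R(F)=2^{\Omega(\N(F)+\Q(F))}$ is optimal up to the constant in the exponent. Second, certificates for the $0$-inputs cannot be short as well, by \citep{auy}.

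\begin{corollary}
\leavevmode
\begin{enumerate}[(a)]
\item For infinitely many $t$, there are families $\mathcal S,\mathcal T$ of subsets of $[t]$ such that deciding disjointness on $\mathcal S\times\mathcal T$ takes $O(\log t)$ qubits but $t^{\Omega(1)}$ bits of randomized communication.
\item Randomized complexity of total functions is not polynomially bounded in $\N(F)$ and the logarithm of the approximate rank of $F$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (a), cover $F^{-1}(1)$ by $t=n^{\Theta(1)}$ rectangles, and map each row and each column to the set of rectangles that meet it. The two sets intersect exactly when $F=1$. For (b), the logarithm of the approximate rank is $O(\Q(F))$ \citep{bdw}.
\end{proof}

Part (b) says that the theorem of Lov\'asz and Saks \citep{ls} has no bounded-error analogue. Equivalently, the log-approximate-rank conjecture, refuted in \citep{cms}, remains false within $\cc{NP}$.

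\section{Conclusion}

We have shown that short certificates do not prevent an exponential quantum advantage for total Boolean functions. The proof stores the address of a shared proof at all solutions of a search problem, and shows that detecting this correlation is as hard as finding a solution.

Some questions remain. The exponent of $L$ in Theorem~\ref{thm:main} is small, mainly because of the index gadget, and we have not optimized it. The protocol in that theorem has two-sided error and does not find the certificate, while Corollary~\ref{cor:onesided} finds it but has weaker parameters. By Theorem~\ref{thm:search}, a search problem with $\Q(\Search)=O(\log M)$ and $\R(\Search)=M^{\Omega(1)}$ would give both features together. Finally, our protocols use interaction to agree on the address, and we do not know whether the separation holds for one-way quantum protocols.

\appendix

\section{Proofs for the General Construction}

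\subsection{Proof of Lemma~\ref{lem:pcp}}\label{app:pcp}

Let $\F$ be the field of characteristic two with $20s\le|\F|<40s$, and fix distinct $e_1,\dots,e_s\in\F$. Let $\cP$ be the space of polynomials over $\F$ of degree at most $2s-2$.

Fix $a$. After adding dummy gates, the circuit for $a$ has exactly $s$ AND gates, which we list in topological order. Write $\gamma_1,\dots,\gamma_s$ for their outputs. The two inputs of gate $j$ are affine functions $\lambda_j,\rho_j$ of $(\bar x,\bar y,\gamma_1,\dots,\gamma_{j-1})$ with coefficients in $\F_2$. The output of the circuit is an affine function $\omega$ of $(\bar x,\bar y,\gamma_1,\dots,\gamma_s)$.

Given $p\in\cP$, evaluate these affine functions over $\F$ at $\gamma_j=p(e_j)$. Let $f_p$ and $g_p$ be the polynomials of degree less than $s$ with $f_p(e_j)=\lambda_j$ and $g_p(e_j)=\rho_j$ for all $j$. We say that $p$ passes test $r$ if
\[
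\omega=1\qquad\text{and}\qquad p(r)=f_p(r)g_p(r).
\]

If $p$ passes more than $2s-2$ tests, then $\omega=1$ and $p=f_pg_p$ as polynomials, so $p$ is a proof. This gives (ii).

For (i), suppose that $p$ is a proof. Evaluating $p=f_pg_p$ at $e_j$ gives $\gamma_j=\lambda_j\rho_j$. By induction on $j$, the $\gamma_j$ are the true gate values. They determine $f_p$ and $g_p$, and hence $p$. Since $\omega=1$, we have $A(x,y)=a$. Conversely, suppose that $A(x,y)=a$. Interpolate the true gate inputs by polynomials $f,g$ of degree less than $s$, and put $p=fg$. The values $p(e_j)$ are the true gate values, so $f_p=f$, $g_p=g$ and $\omega=1$.

For (iii), each of $\omega$, $p(r)$, $f_p(r)$ and $g_p(r)$ is affine in $(\bar x,\bar y,p)$. When the polynomial is additively shared, each of them is the sum of a term known to Alice and a term known to Bob. Alice sends her four terms. \qed

\subsection{Proofs of Lemma~\ref{lem:plant} and Theorem~\ref{thm:lower}}\label{app:lower}

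\begin{proof}[Proof of Lemma~\ref{lem:plant}]
Order $I$ arbitrarily, and measure entropy in nats.

\medskip\noindent\underline{Step 1. Assign a weight to each cell.}
Fix $(x,y)$ and the public coins. The pairs $(U,V)$ that produce a transcript $\tau$ form a rectangle $\mathcal U_\tau\times\mathcal V_\tau$. Alice can compute $\mathcal U_\tau$ from $x$, $\tau$ and the coins, and Bob can compute $\mathcal V_\tau$ in the same way. Let $\alpha_\tau$ and $\beta_\tau$ be the densities of these sets in $G^I$. The null probability of $\tau$ is $\P_0(\tau)=\alpha_\tau\beta_\tau$. We consider only transcripts for which it is positive.

In the null experiment, conditionally on $\tau$, the tables are independent and uniform on $\mathcal U_\tau$ and $\mathcal V_\tau$. With entropies taken under this conditional law, define
\[
b_i=\ln|G|-H(U_i\mid U_{<i}),\qquad b'_i=\ln|G|-H(V_i\mid V_{<i}).
\]
These weights are nonnegative. By the chain rule, $\sum_ib_i=\ln(1/\alpha_\tau)$ and $\sum_ib'_i=\ln(1/\beta_\tau)$. There are at most $2^c$ transcripts, so
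\begin{equation}\label{eq:total}
\E_0\sum_{i\in I}(b_i+b'_i)=\sum_\tau\P_0(\tau)\ln\frac1{\P_0(\tau)}\le c.
\end{equation}
Conditioning on fewer cells can only increase entropy. Therefore, for every $S\subseteq I$,
\begin{equation}\label{eq:subset}
|S|\ln|G|-H(U_S)=\sum_{i\in S}\Big(\ln|G|-H\big(U_i\mid (U_j)_{j\in S,\,j<i}\big)\Big)\le\sum_{i\in S}b_i.
\end{equation}
The same holds for $V$ and $b'$. Write $W=\sum_{i\in S}(b_i+b'_i)$.

\medskip\noindent\underline{Step 2. Bound the distance by the weight of $S$.}
Let $h$ and $h'$ be the densities of $U_S$ and $V_S$ given $\tau$, relative to the uniform law on $G^S$. If $\P_1$ denotes the planted law, Bayes' rule gives
\[
\frac{\P_1(\tau)}{\P_0(\tau)}=|G|^{|S|}\,\P_0(U_S+V_S=d\mid\tau)=\E_u\big[h(u)h'(d-u)\big],
\]
where $u$ is uniform on $G^S$. For nonnegative numbers $t,t'$, we have $tt'\ge\min(t,1)+\min(t',1)-1$. Moreover, $1-\E_u\min(h(u),1)$ is the total variation distance of $U_S$ from uniform, and the left side of \eqref{eq:subset} is its relative entropy from uniform. Pinsker's inequality now yields
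\[
\frac{\P_1(\tau)}{\P_0(\tau)}\ge1-\sqrt{\tfrac12\textstyle\sum_{i\in S}b_i}-\sqrt{\tfrac12\textstyle\sum_{i\in S}b'_i}\ge1-\sqrt W .
\]
This holds for every $d$ and every value of the coins. Averaging over the coins and applying Jensen's inequality, we obtain
\begin{equation}\label{eq:tv}
\Delta(x,y,S,d)=\E_0\Big(1-\frac{\P_1(\tau)}{\P_0(\tau)}\Big)_+\le\E_0\min(1,\sqrt W)\le\sqrt{\E_0\min(1,W)}.
\end{equation}

\medskip\noindent\underline{Step 3. Sample cells according to their weights.}
On input $(x,y)$, the players draw independent uniform tables and run $\Pi$. Alice then selects each $i\in I$ with probability $1-e^{-b_i}$, and Bob selects each $i$ with probability $1-e^{-b'_i}$, all independently. Each player announces the selected cells if there are at most $c/\eta$ of them, and announces the empty set otherwise. Let $\Lambda$ be the union of the announced sets. This protocol does not depend on $S$ or $d$, and it has the stated cost and list size.

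Given the coins of $\Pi$ and $\tau$, some cell of $S$ is selected with probability $1-e^{-W}\ge\frac12\min(1,W)$. By \eqref{eq:total}, the expected total number of selections is at most $c$. By Markov's inequality, the probability that either player exceeds the limit is at most $\eta$. Hence $\P(\Lambda\cap S\ne\emptyset)\ge\frac12\E_0\min(1,W)-\eta$, and \eqref{eq:tv} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $\Pi$ compute $F_A$ with cost $c$. Apply Lemma~\ref{lem:plant} with $I=\cA$, $G=\cP$ and $\eta=1/50$.

Suppose that $A(x,y)=a\ne\bot$. Take $S=\{a\}$, and let $d$ be the proof for $(a,x,y)$. In the planted experiment $F_A=0$ always. In the null experiment, Lemma~\ref{lem:pcp}(i) shows that $F_A=0$ with probability $1/|\cP|\le1/40$. Thus
\[
\Delta(x,y,S,d)\ge\tfrac23-\tfrac13-\tfrac1{40}>0.3,
\]
and the list contains $a$ with probability at least $0.045-0.02=0.025$. The union of a constant number of independent lists contains $a$ with probability at least $2/3$. It has size $O(c)$ and costs $O(c\log s)$ bits, so $\List(A)=O(c)$.
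\end{proof}

\section{Proof of Theorem~\ref{thm:search}}\label{app:search}

We first record a consequence of Lemma~\ref{lem:plant}, which we will use again in Appendix~\ref{app:main}.

\begin{lemma}\label{lem:solve}
Fix $0<\delta\le1$. Let $\Pi$ be a public-coin protocol of cost $c\ge1$ on inputs $(x,U)$ and $(y,V)$, with $U,V\in G^M$, and let $a\in G$ be a function of its public coins. Suppose that
\[
\Delta\big(x,y,S(x,y),(a,\dots,a)\big)\ge\delta\qquad\text{for every }(x,y).
\]
Then $\R(\Search)=O_\delta(c\log M)$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:plant} with $I=[M]$ and $\eta=\delta^2/4$. On every input, the list contains a solution with probability at least $\delta^2/4$. Each entry can be checked with two bits. Repeat $O(\delta^{-2})$ times.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:search}]
By the discussion before the theorem, Assumption~\ref{asmp} holds with $s=O(M^3)$. After finding $w\in S(x,y)$, the players can exchange $U_w$ and $V_w$ to identify a rectangle of \eqref{eq:cover} containing their input. All the upper bounds therefore follow from parts (a) and (c) of Theorem~\ref{thm:upper}.

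For the lower bound, let $k=\List(A)$. By Theorem~\ref{thm:lower}, it suffices to prove $\R(\Search)=O(k\log^2M)$. If $k>M$, this holds because Alice can send her $M$ membership bits and Bob can reply with a solution.

Suppose that $k\le M$. Let $\Pi$ be the list protocol in the definition of $\List(A)$, with an additional public coin $a$ that is uniform on $G$ and is never used. Fix $(x,y)$, and plant $(a,\dots,a)$ on $S(x,y)$. In the planted experiment the address is $a$, so the list contains $a$ with probability at least $2/3$. In the null experiment the list is independent of $a$, so it contains $a$ with probability at most $k/|G|\le1/4$. This event is determined by the coins and the transcript. Lemma~\ref{lem:solve} applies with $\delta=5/12$ and $c=O(k\log M)$, and gives the claim.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{app:main}

\subsection{Preliminaries}

We use two published results.

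\begin{fact}[\citep{ks,razborov92}]\label{fact:disj}
Deciding whether two subsets of $[t]$ intersect, under the promise that they share at most one element, has randomized communication complexity $\Omega(t)$.
\end{fact}

\begin{fact}[{\citep[Theorem~2]{gpw}}]\label{fact:gpw}
Let $K=\nu^{256}$, and let $\Pi$ be a deterministic protocol of cost $c$ on inputs $\xi\in[K]^\nu$ and $\zeta\in(\{\pm1\}^K)^\nu$. There is a randomized decision tree of depth $O(c/\log\nu)$ with the following property. For every $z\in\{\pm1\}^\nu$, the law of its output on $z$ is within total variation distance $o(1)$ of the law of the transcript of $\Pi$ on a uniformly random pair $(\xi,\zeta)$ satisfying $\zeta_j(\xi_j)=z_j$ for all $j$. The error tends to zero as $\nu\to\infty$, uniformly in $\Pi$ and $z$.
\end{fact}

The next lemma is due to Raz and Wigderson \citep{rw}. We include their reduction to make clear that it applies to randomized protocols.

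\begin{lemma}\label{lem:rw}
The matching game of Section~\ref{sec:log} satisfies $\R(\Search)=\Omega(n)$.
\end{lemma}

\begin{proof}
Let Alice hold $\sigma\subseteq[n-1]$ and Bob hold $\sigma'\subseteq[n-1]$, with $|\sigma\cap\sigma'|\le1$. Use the vertex set $[n]\times\{0,1,2\}$. For $i<n$, Alice joins $(i,0)$ to $(i,1)$ if $i\in\sigma$, and to $(i,2)$ otherwise. Bob takes $(i,2)$ if $i\in\sigma'$, and $(i,0)$ otherwise. Edge $i$ avoids Bob's set exactly when $i\in\sigma\cap\sigma'$. Alice adds the dummy edge $\{(n,0),(n,1)\}$, which is always a solution.

The players relabel the vertices by a public uniformly random permutation and run the search protocol. They accept if it returns a valid solution other than the dummy edge. If the sets are disjoint, they never accept. Otherwise there are exactly two solutions, and a permutation that exchanges these two edges preserves the instance. Given the relabeled instance, each solution is therefore equally likely to be the dummy edge, and the players accept with probability at least $1/3$. Three repetitions and Fact~\ref{fact:disj} finish the proof.
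\end{proof}

We now define the distribution of the hint, following \citep{aaronson}. Let $H$ be the orthogonal matrix with entries $H_{uv}=(-1)^{u\cdot v}/\sqrt n$, and let $g$ be a standard Gaussian vector indexed by $G$. For $a\in G$, let $\mathcal D_a$ be the law of $(\varphi,\psi)$, where
\[
\varphi(u)=\operatorname{sign}(g_u),\qquad \psi(v)=(-1)^{a\cdot v}\operatorname{sign}\big((Hg)_v\big).
\]
Let $\widetilde{\mathcal D}_a$ be the law of a uniformly random pair $(\xi,\zeta)$ that encodes a sample from $\mathcal D_a$.

\begin{lemma}\label{lem:hint}
\leavevmode
\begin{enumerate}[(i)]
\item Under $\mathcal D_a$, we have $\P(\Phi_a\ge1/2)\ge1/4$.
\item Let $a$ be uniform on $G$ and let $(\xi,\zeta)\sim\widetilde{\mathcal D}_a$. Suppose that a deterministic protocol of cost at most $Ck\log n$ on $(\xi,\zeta)$ outputs a list of at most $k\le n^{1/4}$ elements of $G$. Then the list contains $a$ with probability at most $O_C(k^2/\sqrt n)+o(1)$.
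\end{enumerate}
\end{lemma}

\begin{proof}
(i) Under $\mathcal D_a$,
\[
\Phi_a=\frac1n\sum_{u,v}H_{uv}\operatorname{sign}(g_u)\operatorname{sign}\big((Hg)_v\big).
\]
The standard Gaussians $g_u$ and $(Hg)_v$ have correlation $H_{uv}$, so the product of their signs has mean $\frac2\pi\arcsin H_{uv}$. Hence $\E\Phi_a=\frac2\pi\sqrt n\arcsin(1/\sqrt n)\ge2/\pi$. Since $H$ is orthogonal, $\Phi_a\le1$. It follows that $\P(\Phi_a\ge1/2)\ge4/\pi-1>1/4$.

(ii) First consider a deterministic decision tree of depth $T<2\sqrt n$, and put $\theta=T/(2\sqrt n)$. A leaf fixes $T_1$ values of $\varphi$ and $T_2$ values of $\psi$, where $t=T_1+T_2\le T$. Its probability under uniform signs is $2^{-t}$. Under $\mathcal D_a$, it is the probability of an orthant for a centered Gaussian vector with covariance
\[
\Sigma=\begin{pmatrix}I&J\\J^\top&I\end{pmatrix},
\]
where $J$ is a $T_1\times T_2$ submatrix of $H$. We have $\|J\|\le\sqrt{T_1T_2/n}\le\theta$, so the eigenvalues of $\Sigma$ lie in $[1-\theta,1+\theta]$. The Gaussian density at $z\in\mathbb R^t$ is thus at least
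\[
\big(2\pi(1+\theta)\big)^{-t/2}\exp\Big(-\frac{\|z\|^2}{2(1-\theta)}\Big).
\]
Integrating over the orthant shows that the leaf has probability at least
\[
2^{-t}\Big(\frac{1-\theta}{1+\theta}\Big)^{t/2}\ge2^{-t}(1-\theta)^t\ge2^{-t}(1-T\theta).
\]
So for every $a$, the law of the leaf under $\mathcal D_a$ is within total variation distance $T\theta=T^2/(2\sqrt n)$ of its law under uniform signs.

On uniform signs, the output of the tree is independent of $a$. A tree that outputs a list of at most $k$ elements therefore includes $a$, on a sample from $\mathcal D_a$ with $a$ uniform, with probability at most $k/n+T^2/(2\sqrt n)$. By averaging, the same bound holds for randomized trees. Now apply Fact~\ref{fact:gpw} with $\nu=2n$. It simulates the protocol, with error $o(1)$, by a randomized tree of depth $T=O_C(k)$, and $T<2\sqrt n$ for large $n$. We let the tree output the list determined by the simulated transcript, or the empty list if the simulation fails.
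\end{proof}

\subsection{Completing the proof}

\noindent\underline{Step 1. Verify Assumption~\ref{asmp}.}
The $Mn^2$ rectangles in \eqref{eq:cover}, with no constraint on $(\xi,\zeta)$, cover all inputs. If the address is $a$, the first requirement in \eqref{eq:hint} shows that every rectangle containing the input has label $a$.

For Condition~2, append $\xi$ and $\zeta$ to the encodings used in Section~\ref{sec:search}. A circuit of size $\mathrm{poly}(n)$ recovers the $2n$ signs, computes the integer $n^{3/2}\Phi_a$, and compares it with a fixed threshold. Hence Assumption~\ref{asmp} holds with $s=n^{O(1)}$, and the input length is $n^{\Theta(1)}$. Theorem~\ref{thm:upper}(a) gives $\N(F)=O(\log n)$.

\medskip\noindent\underline{Step 2. Construct the quantum predictor.}
Let $D_\varphi$ and $D_\psi$ be the diagonal matrices with entries $\varphi$ and $\psi$. The players can apply either matrix to a register held by Alice using $O(\log n)$ qubits, by the simulation of \citep{bcw}. Alice maps $|j\rangle|0\rangle$ to $|j\rangle|\xi_j\rangle$ and sends both registers. Bob multiplies $|j\rangle|l\rangle$ by $\zeta_j(l)$ and returns them. Alice then uncomputes the second register.

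In this way Alice prepares $HD_\psi HD_\varphi H|0\rangle$. The amplitude of this state at $|a\rangle$ is $\Phi_a(\varphi,\psi)$. If the address is $a$, measuring the state gives $a$ with probability at least $1/4$. Theorem~\ref{thm:upper}(b) gives $\Q(F)=O(\log n)$.

\medskip\noindent\underline{Step 3. Bound the list complexity.}
Suppose that $k=\List(A)\le\varepsilon n^{1/4}$, where $\varepsilon>0$ is a small constant. Let $\Gamma$ be the corresponding list protocol, whose cost is $O(k\log n)$. Define a protocol $\Pi$ on inputs $(x,U)$ and $(y,V)$ as follows. Using public coins, draw $a$ uniformly from $G$ and draw $(\xi,\zeta)\sim\widetilde{\mathcal D}_a$. Then run $\Gamma$ on $(x,U,\xi)$ and $(y,V,\zeta)$ with fresh coins.

Fix $(x,y)$, and plant $(a,\dots,a)$ on $S(x,y)$. In the planted experiment, the address equals $a$ whenever $\Phi_a\ge1/2$. By Lemma~\ref{lem:hint}(i), the list contains $a$ with probability at least $\frac14\cdot\frac23=\frac16$.

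In the null experiment, the tables $U,V$ and the coins of $\Gamma$ are independent of $(a,\xi,\zeta)$. After conditioning on them, $\Gamma$ is a deterministic protocol on $(\xi,\zeta)$. By Lemma~\ref{lem:hint}(ii), the list contains $a$ with probability $O(\varepsilon^2)+o(1)$. This is at most $1/12$ if $\varepsilon$ is small enough and $n$ is large enough.

Thus Lemma~\ref{lem:solve} applies to $\Pi$ with $\delta=1/12$, and it gives
\[
\R(\Search)=O(k\log^2n)=O(n^{1/4}\log^2n).
\]
For large $n$, this contradicts Lemma~\ref{lem:rw}. We conclude that $\List(A)>\varepsilon n^{1/4}$, and Theorem~\ref{thm:lower} gives $\R(F)=\Omega(n^{1/4})$. \qed

\begin{thebibliography}{99}\small

\bibitem{aaronson} S. Aaronson. BQP and the polynomial hierarchy. \emph{STOC}, 2010.

\bibitem{abk} S. Aaronson, S. Ben-David and R. Kothari. Separations in query complexity using cheat sheets. \emph{STOC}, 2016.

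\bibitem{auy} A. Aho, J. Ullman and M. Yannakakis. On notions of information transfer in VLSI circuits. \emph{STOC}, 1983.

\bibitem{adgg} R. Anselm, M. Ding, D. Gilboa and S. Grewal. Optimal and verifiable quantum advantages in communication complexity. arXiv:2610.05585, 2026.

\bibitem{anshu} A. Anshu, A. Belovs, S. Ben-David, M. G\"o\"os, R. Jain, R. Kothari, T. Lee and M. Santha. Separations in communication complexity using cheat sheets and information complexity. \emph{FOCS}, 2016.

\bibitem{beals} R. Beals, H. Buhrman, R. Cleve, M. Mosca and R. de Wolf. Quantum lower bounds by polynomials. \emph{J. ACM}, 48(4), 2001.

\bibitem{bk} S. Ben-David and S. Kundu. Oracle separation of QMA and QCMA with bounded adaptivity. \emph{ICALP}, 2024.

\bibitem{and} S. K. Bhattacharya, F. Byramji, A. Chattopadhyay, Y. Dahiya and S. Lovett. Quantum-classical equivalence for AND-functions. arXiv:2606.03249, 2026.

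\bibitem{boneh} D. Boneh, E. Boyle, H. Corrigan-Gibbs, N. Gilboa and Y. Ishai. Zero-knowledge proofs on secret-shared data via fully linear PCPs. \emph{CRYPTO}, 2019.

\bibitem{bcw} H. Buhrman, R. Cleve and A. Wigderson. Quantum vs.\ classical communication and computation. \emph{STOC}, 1998.

\bibitem{bdw} H. Buhrman and R. de Wolf. Communication complexity lower bounds by polynomials. \emph{CCC}, 2001.

\bibitem{cms} A. Chattopadhyay, N. Mande and S. Sherif. The log-approximate-rank conjecture is false. \emph{J. ACM}, 67(4), 2020.

\bibitem{gav1} D. Gavinsky. On the quantum communication complexity of total functions. arXiv:2608.18784, 2026.

\bibitem{gav2} D. Gavinsky. $\cc{BQP}$ is not contained in $\cc{MA}$. arXiv:2610.24742, 2026.

\bibitem{ggjl} M. G\"o\"os, T. Gur, S. Jain and J. Li. Quantum communication advantage in TFNP. \emph{STOC}, 2025. arXiv:2411.03296.

\bibitem{gpw} M. G\"o\"os, T. Pitassi and T. Watson. Query-to-communication lifting for BPP. \emph{SIAM J. Comput.}, 49(4), 2020. Numbering as in arXiv:1703.07666.

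\bibitem{ks} B. Kalyanasundaram and G. Schnitger. The probabilistic communication complexity of set intersection. \emph{SIAM J. Discrete Math.}, 5(4), 1992.

\bibitem{legall} F. Le Gall. Improved separations between quantum and classical communication complexity of total functions. arXiv:2609.16726, 2026.

\bibitem{ls} L. Lov\'asz and M. Saks. Communication complexity and combinatorial lattice theory. \emph{J. Comput. Syst. Sci.}, 47(2), 1993.

\bibitem{raz} R. Raz. Exponential separation of quantum and classical communication complexity. \emph{STOC}, 1999.

\bibitem{rw} R. Raz and A. Wigderson. Monotone circuits for matching require linear depth. \emph{J. ACM}, 39(3), 1992.

\bibitem{razborov92} A. Razborov. On the distributional complexity of disjointness. \emph{Theoret. Comput. Sci.}, 106(2), 1992.

\bibitem{razborov03} A. Razborov. Quantum communication complexity of symmetric predicates. \emph{Izv. Math.}, 67(1), 2003.

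\bibitem{roetteler} M. R\"otteler. Quantum algorithms for highly non-linear Boolean functions. \emph{SODA}, 2010.

\bibitem{ww} H. Wang and P. Wu. Efficient randomized communication without large monochromatic rectangles. arXiv:2609.20763, 2026.

\bibitem{yz} T. Yamakawa and M. Zhandry. Verifiable quantum advantage without structure. \emph{J. ACM}, 71(3), 2024.

\end{thebibliography}

\end{document}
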